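# Learning single index models with gradient flow: near-linear sample size at every information exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cost of learning a Gaussian single index model by gradient methods is usually described by the information exponent $k$ of the link. Online SGD needs about $d^{k-1}$ samples, and existing guarantees for gradient flow on an empirical risk also involve a power of $d$ that grows with $k$. We show that gradient flow need not pay this price. For the Hermite link of any degree $k\ge3$ and any small $\varepsilon>0$, randomly initialized gradient flow on the empirical correlation loss recovers the signal from $d^{1+\varepsilon}$ samples. It needs no label preprocessing, truncation, smoothing or added noise. The flow finds the signal through the variance of the empirical risk. For a general class of labels, we locate a sharp threshold for this effect and determine the recovery time to leading order. The proof extends the dynamical cavity method to logarithmic times in a landscape where the trajectory has no stability margin.

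## 1 Introduction

Single index models are the basic test case for how gradient methods find low-dimensional structure in high-dimensional data. We observe $n$ i.i.d. pairs $(x_i,y_i)$ with

$$x_i\sim\mathcal N(0,I_d),\qquad z_i=\langle x_i,\theta^*\rangle,\qquad y_i\sim \mathsf P(\cdot\mid z_i),\tag{1.1}$$

and wish to estimate the unit vector $\theta^*$. The standard hard example is $y=h_k(z)$, where $h_k$ is the orthonormal Hermite polynomial of degree $k\ge3$. The most direct algorithm minimizes the empirical correlation loss over the unit sphere by gradient flow:

$$\mathcal L_n(\theta)=-\frac1n\sum_{i=1}^n y_ih_k(\langle x_i,\theta\rangle),\qquad \frac{d\theta^t}{dt}=-\nabla\mathcal L_n(\theta^t),\qquad \theta^0\sim \mathrm{Unif}(\mathbb S^{d-1}).\tag{1.2}$$

Here $\nabla$ is the spherical gradient.

The population loss is proportional to $-m^k$, where $m=\langle\theta,\theta^*\rangle$. It is therefore very flat at a random starting point, where $m\asymp d^{-1/2}$. The order $k$ of this zero is the *information exponent*. For online SGD with small steps, $d^{k-1}$ samples are necessary and sufficient up to logarithms [4], in agreement with the threshold for gradient dynamics in tensor PCA [3]. For gradient flow on an empirical squared loss, the guarantees of [5, 22] require about $d^k$ samples. Smoothing the correlation loss [12], or averaging a Langevin trajectory on it [28], lowers the exponent to about $k/2$. Yet $\widetilde O(d)$ samples suffice for polynomial links if one may first transform the labels [7, 13].

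Dynamical mean field theory (DMFT) describes gradient methods exactly over bounded times [6]. Chen and Shen [8] carried this description to infinite time, under spectral initialization and the assumption that the trajectory enters a region of strong convexity. They pointed out that a random start needs a logarithmic horizon, which the existing theory does not reach. For (1.2) there is a second obstacle: near the equator $m=0$, the landscape resembles a spherical spin glass, and the flow finds no strongly convex region there. This leaves two questions.

1. Does the information exponent govern the sample complexity of gradient flow on the empirical risk?
2. Can the mean field description be continued up to the time of recovery without a benign region?

Our contributions are as follows.

- **Near-linear sample size.** For $y=h_k(z)$ and every $k\ge3$, the flow (1.2) recovers $\theta^*$ from $d^{1+\varepsilon}$ samples (Corollary 2.5). The exponent $1$ is optimal, since order $d$ samples are necessary for any method.
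- **A sharp threshold and the recovery time.** For general labels, the relevant quantity is $\kappa=\mathbb E[z^2y^2]/\mathbb E[y^2]$. If $\kappa>2$, the overlap grows exponentially at an explicit rate. Recovery then occurs at time $(b_*+o(1))\sqrt{n/d}\,\log d$, with $b_*$ explicit. If $\kappa\le2$ and $k\ge4$, there is no recovery on this time scale (Theorem 2.4).
- **A cavity method for unstable dynamics.** Leave-out trajectories may separate from the true one along a few unstable directions. We correct them in those directions using only $\mathrm{polylog}(d)$ bits, and take a union bound over the corrections. This shows that the response becomes time translation invariant, with polynomial rather than exponential decay.

**Related literature.** Reusing data can act as an implicit transformation of the labels. Dandi et al. [14] used this to obtain weak recovery of non-even targets after two full-batch steps. Lee et al. [19] and Arnaboldi et al. [1] obtained near-linear sample sizes for algorithms that take two steps on each fresh batch. These results rely on the effect of discrete steps. Tsiolis et al. [26] quantified the role of the step size, and noted the puzzle that bounds for full-batch gradient flow still depend on the information exponent. Kovačević et al. [18] separated full-batch from online training by a logarithmic factor for a truncated quadratic link, where $k=2$.

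The scenario in which a flow first reaches marginal states and then leaves along a Hessian outlier comes from statistical physics [23]. Montanari and Wang [21] located such outliers at bounded times when $n\asymp d$, and left the connection with the later dynamics as a hypothesis. For approximate message passing, growth from a random start was proved in [9, 20] using anti-concentration, which we also use. The loss plateau in Theorem 2.4 is the threshold energy of the pure spherical spin glass [2, 11, 24].

We also borrow the following tools: leave-one-out and random-sign sequences [10], the covering of unstable directions by singular vectors [15], and the formula for the response in terms of non-crossing pairings [17].

**Paper organization.** Section 2 states the results. Section 3 proves uniform estimates on the landscape, and Section 4 develops the cavity method. Section 5 derives an equation for the overlap, which Section 6 analyzes.

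**Notation.** We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_*$ for the nuclear norm, and $P_v=I-vv^\top$. For symmetric $A$, $\lambda_1(A)$ is the largest eigenvalue and $\bar\lambda_r(A)$ is the mean of the $r$ largest. The function $\bar\lambda_r$ is subadditive. "W.h.p." means with probability tending to one. We write $X\prec Y$, or $X=O_\prec(Y)$, if w.h.p. $|X|\le d^{o(1)}Y$ uniformly over all free times, points and indices. Constants $C,c>0$ do not depend on $n,d$. We use the Bernstein, Hoeffding, Hanson–Wright and Gaussian concentration inequalities in their standard forms [27].

## 2 Main results

### 2.1 Model setup and preliminaries

Fix $k\ge3$ and the law of $(z,y)$, and let $d\to\infty$ with $\log n/\log d\to\alpha$.

**Assumption 2.1.** We have $\mathbb Ey^2=1$, $\mathbb E\exp(|y|^c)<\infty$ for some $c>0$, and $c_k:=\mathbb E[yh_k(z)]>0$. Moreover, one of the following holds.

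1. (Even case) $k$ is even, $(z,y)$ has the same law as $(-z,y)$, and $1<\alpha<k-1$.
2. (Odd case) $k$ is odd, $\mathbb E[zy^3]>0$, and $1<\alpha<21/20$.

**Definition 2.2.** A *trajectory* is a continuous, piecewise $C^1$ curve on the sphere with $\|\frac{d}{dt}\theta^t+\nabla\mathcal L_n(\theta^t)\|\le n^{-3}$. Its starting point $\theta^0$ is uniform and independent of the data.

This covers the flow (1.2). It also covers interpolated projected gradient descent with any step size at most $n^{-k-4}$, because w.h.p. $\nabla\mathcal L_n$ is bounded and Lipschitz with constant $n^{k/2}$.

Set $\kappa=\mathbb E[z^2y^2]$, $\sigma=\sqrt{k(k-1)}$ and $t_d=\sqrt{n/d}\,\log d$. The overlap starts its growth from the scale

$$\varsigma=d^{-1/2}\ \text{ (even case)},\qquad \varsigma=\sqrt{d/n}\ \text{ (odd case)}.$$

When $\kappa>2$, define

$$\lambda=\sigma\Big(\frac{\kappa}{\sqrt{\kappa-1}}-2\Big)>0,\qquad b_*=\frac1{2(k-2)\lambda}\times\begin{cases}k-1-\alpha&\text{(even case)},\\ (k-3)(\alpha-1)&\text{(odd case)}.\end{cases}$$

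**Example 2.3 (Hermite link).** Let $y=(h_k(z)+\xi)/\sqrt{1+v}$, where $\xi$ is independent centered sub-Gaussian noise of variance $v\ge0$. The identity $zh_k=\sqrt{k+1}\,h_{k+1}+\sqrt k\,h_{k-1}$ gives
$$\kappa=\frac{2k+1+v}{1+v}.$$
Thus $\kappa>2$ exactly when $v<2k-1$. For odd $k$, $\mathbb E[zy^3]$ is a positive multiple of $\mathbb E[h_k^2h_{k-1}]>0$. So the conditions on the labels in Assumption 2.1 hold for every $k$.

### 2.2 Recovery from random initialization

**Theorem 2.4.** Under Assumption 2.1, the following holds for any trajectory and any fixed $b>0$.

1. (Recovery) If $\kappa>2$ and $b>b_*$, then w.h.p.
$$\sup_{t\ge bt_d}\ \min_\pm\|\theta^t\mp\theta^*\|\le\sqrt{d/n}\,\log d.$$
2. (Search phase) If $\kappa>2$ and $b<b_*$, then $|\langle\theta^{bt_d},\theta^*\rangle|=\varsigma\, d^{\lambda b+o_P(1)}$, which tends to zero.
3. (Below the threshold) If $\kappa\le2$ and $k\ge4$, then $\sup_{t\le bt_d}|\langle\theta^t,\theta^*\rangle|\le\varsigma\, d^{o_P(1)}$.

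In cases 2 and 3, $\sqrt{n/d}\,\mathcal L_n(\theta^{bt_d})\to-2\sqrt{(k-1)/k}$ in probability.

**Corollary 2.5.** Let $k\ge3$, $y=h_k(z)$, $0<\varepsilon<1/20$ and $n=\lceil d^{1+\varepsilon}\rceil$. Then w.h.p. the flow (1.2) comes within distance $d^{-\varepsilon/2}\log d$ of $\pm\theta^*$ in time $O(d^{\varepsilon/2}\log d)$, and stays there.

**Remark 2.6.** The corollary goes below the correlational statistical query bound $d^{k/2}$ (see [12]), although the loss is linear in the labels. That bound treats sampling error as adversarial, whereas here the sampling error carries the signal. There is also no conflict with the lower bounds of [13], since $\kappa\ne1$ forces the generative exponent to be at most two.

**Remark 2.7 (Scope).** We do not treat the squared loss, other activations, or $n\asymp d$. For even $k$, the theorem covers every exponent $\alpha$ strictly between $1$ and the online threshold $k-1$. For odd $k$, we have not optimized the bound $21/20$. Part 3 says nothing about times much longer than $t_d$.

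### 2.3 The mean field equation for the overlap

Let $S(\tau)$ be the moment generating function of the semicircle law on $[-2\sigma,2\sigma]$. Put $K_\infty(\tau)=\kappa\sigma^2e^{-2\sigma\tau}S(\tau)$. This kernel is positive, decreasing, and of order $\tau^{-3/2}$ at infinity. In time units of $\sqrt{n/d}$, Corollary 4.5 and Proposition 5.1 make precise the equation

$$\dot m_t\approx kc_k\sqrt{n/d}\;m_t^{k-1}-2\sigma m_t+\int_0^tK_\infty(t-s)\,m_s\,ds .$$

The first term is the population drift. The other two come from fitting the sampling noise, and they are linear in $m$ for every $k$. The factor $\kappa$ appears because this noise has $\kappa$ times more variance along $\theta^*$ than in other directions.

For $\beta\ge0$ and $x=\beta+2\sigma$, the Stieltjes transform of the semicircle law gives

$$\widehat K(\beta):=\int_0^\infty e^{-\beta\tau}K_\infty(\tau)\,d\tau=\frac\kappa2\Big(x-\sqrt{x^2-4\sigma^2}\Big).\tag{2.1}$$

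The equation $\widehat K(\beta)=\beta+2\sigma$ has a positive root exactly when $\kappa>2$, and that root is $\lambda$. We set $\lambda=0$ when $\kappa\le2$. In both cases $\widehat K(\beta)<\beta+2\sigma$ for $\beta>\lambda$.

## 3 Uniform estimates on the landscape

### 3.1 Coordinates and stopping times

Throughout the proofs,

$$N=d-1,\quad D=\sqrt{n/N},\quad \varrho=\min(D,\sqrt d)^{-1/(2k)},$$
$$\Lambda=\log^{2/3}d,\quad r=\lceil\log^2d\rceil,\quad M=\log^5d,\quad t_1=\lceil(\log\log d)^2\rceil .$$

Thus $\varrho\le d^{-c}$, $\max(1/D,d^{-1/2})\le\varrho^6$ and $D\varrho^k\ge\sqrt D$. We rescale time by writing $\theta_t=\theta^{Dt}$, and set $T=bt_d/D=(b+o(1))\log d$.

Identify the orthogonal complement of $\theta^*$ with $\mathbb R^N$, and write

$$x_i=z_i\theta^*+g_i,\qquad \theta_t=m_t\theta^*+\sqrt{1-m_t^2}\,u_t,\qquad m_t^\star=\sup_{s\le t}|m_s| .$$

Replace $y_i$ by $y_i\mathbf 1\{|y_i|\le\log^Cd\}$ with $C$ large. W.h.p. this changes no label, and it changes each moment by $O(n^{-10})$.

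Let $\chi$ be a smooth function equal to $1$ on $[-2,2]$ and to $0$ outside $[-3,3]$. Put $\tilde h_j(w)=h_j(w)\chi(w/M)$. This cutoff is only a proof device, and we will show that the trajectory never meets it. For unit vectors $\theta\in\mathbb R^d$ and $u\in\mathbb R^N$, define

$$F(\theta)=\frac1{\sqrt{nN}}\sum_iy_i\tilde h_k(\langle x_i,\theta\rangle)=:c_kD\langle\theta,\theta^*\rangle^k+\Xi(\theta),$$

$$H_j(u)=\frac{1}{\sqrt{nN}}\binom kj^{1/2}\sum_iy_ih_j(z_i)\,\tilde h_{k-j}(\langle g_i,u\rangle),\qquad0\le j<k .$$

Let $H_k=(nN)^{-1/2}\sum_iy_ih_k(z_i)=D(c_k+o_P(1))$. Extend all functions to be homogeneous of degree zero, so that Euclidean and spherical gradients agree on the sphere. Note that $\Xi=H_0$ on $\mathbb R^N$. A superscript $B$ restricts a sum to $i\in B$.

Let $T_M$ be the first time at which $\max_i|\langle x_i,\theta_t\rangle|\ge M$. Before $T_M$ we have $\dot\theta_t=\nabla F(\theta_t)+O(n^{-2})$. Put $\pi_t=D|m_t|^{k-2}\sqrt{1-m_t^2}$. The search phase ends at

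$$T_*=T\wedge T_M\wedge\inf\Big\{t:\ |m_t|\ge\varrho\ \text{ or }\int_0^t\pi_s\,ds\ge\Lambda\log d\Big\}.$$

On $[0,T_*]$, w.h.p. all $|\langle g_i,u_t\rangle|<2M$. The Hermite addition formula then gives $F=\sum_{j=0}^km^j(1-m^2)^{(k-j)/2}H_j(u)$ near $\theta_t$. In these coordinates, gradient flow reads $\dot m=(1-m^2)\partial_mF$ and $\dot u=(1-m^2)^{-1}\nabla_uF$. Hence

$$\dot m_t=(p_t-\mu_t)m_t+H_1(u_t)+2m_tH_2(u_t)+O(\Lambda m_t^2+n^{-2}),\tag{3.1}$$
$$\dot u_t=\nabla H_0(u_t)+m_t\nabla H_1(u_t)+O(\Lambda m_t^2+n^{-2}),\tag{3.2}$$

where $\mu_t=kH_0(u_t)$ and $p_t=kH_k(1-m_t^2)m_t^{k-2}$. The error bounds use Lemma 3.1 below.

After $T_*$, we redefine $u_t$ by continuing it along the gradient flow of $H_0$. Then $\|\dot u-\nabla H_0(u)\|\le2\Lambda\varrho$ at all times. Differentiating $\mu_t$ gives

$$\mu_t-\mu_s\ge\int_s^t\|\dot u\|^2-o(1),\qquad 0\le s\le t\le T+\log d.\tag{3.3}$$

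Also $\mathbb E\mu_0^2=O(1/d)$, so w.h.p. $\mu_t\ge-1$ on this interval.

Finally, let $u^\circ$ be the *null flow*, defined by $\dot u^\circ=\nabla H_0(u^\circ)$ and $u_0^\circ=u_0$. Since $e^{C\Lambda t_1}=d^{o(1)}$, Gronwall's inequality gives

$$\|u_t-u_t^\circ\|\prec\varrho,\qquad t\le t_1.\tag{3.4}$$

### 3.2 Derivatives and spectrum

Fix a partition of $[n]$ into *large blocks*, with sizes in $[n\varrho,2n\varrho]$. For a unit vector $v\in\mathbb R^N$, set

$$W(v)=\frac1{\sqrt{nN}}\sum_iy_i\tilde h_k''(\langle g_i,v\rangle)\,P_v(g_ig_i^\top-I)P_v .$$

**Lemma 3.1.** W.h.p. the following holds for all $\Phi\in\{H_0,\dots,H_{k-1},\Xi\}$ and all unit vectors $v,v'$.

1. $|\Phi(v)|+\|\nabla\Phi(v)\|+\|\nabla^2\Phi(v)\|\le\Lambda$. For $H_j^B$ with $B$ a large block, the bound is $\Lambda\varrho^{1/2}$.
2. $\|\nabla^2\Phi(v)-\nabla^2\Phi(v')\|\prec\|v-v'\|+1/D$.
3. Up to a bounded matrix of rank at most two and a matrix of norm $O_\prec(1/D)$,
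$$\frac kn\sum_iy_i^2z_i^2\,\tilde h_{k-1}'(\langle g_i,v\rangle)\,\tilde h_{k-1}'(\langle g_i,v'\rangle)\,g_ig_i^\top=\kappa\sigma^2\langle v,v'\rangle^{k-2}I .$$
4. $\nabla^2H_0(v)=W(v)-\big(kH_0(v)+O_\prec(1/D)\big)P_v-\nabla H_0(v)v^\top-v\nabla H_0(v)^\top$.

*Proof.* We may truncate $z_i$ at $\log d$ in the weights. Fix $v,v'$ and a unit test vector. Each quantity to be bounded, evaluated on the test vector, has the form $(nN)^{-1/2}\sum_{i\in B}\xi_i$, after multiplication by $D$ in part 3. Here $B$ is $[n]$ or a large block, and the $\xi_i$ are i.i.d. with sub-exponential norm at most $\log^Cd$.

Their means are $O(n^{-5})$. Indeed, $\mathbb Eh_j(\langle g,v\rangle)=0$ for $j\ge1$ and $\mathbb E[yh_k(\langle x,\theta\rangle)]=c_k\langle\theta,\theta^*\rangle^k$ hold identically on the sphere. In part 3, the untruncated mean acts on $\{v,v'\}^\perp$ as the stated scalar.

Cauchy–Schwarz gives $\mathbb E|\xi|^p\le p!\,\|\xi\|_{L^4}^2(\log^Cd)^{p-2}$. By Bernstein's inequality, for any fixed $A$, with probability $1-e^{-Ad\log d}$,

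$$\Big|\frac1{\sqrt{nN}}\sum_{i\in B}\xi_i\Big|\le C_A\|\xi\|_{L^4}\sqrt{\frac{|B|\log d}n}+\frac{\log^Cd}D .$$

We have $\|\xi\|_{L^4}\le C$ in parts 1 and 3, and $\|\xi\|_{L^4}\prec\|v-v'\|$ in part 2.

For part 4, differentiation shows that the coefficient of $-P_v$ is $(nN)^{-1/2}\sum_iy_i(w\tilde h_k'-\tilde h_k'')(\langle g_i,v\rangle)$. The function $w\tilde h_k'-\tilde h_k''-k\tilde h_k$ vanishes for $|w|\le2M$, so the corresponding $\|\xi\|_{L^4}$ is at most $n^{-5}$.

On the event $\max_i\|x_i\|\le2\sqrt d$, all these quantities are $n^C$-Lipschitz in the vectors involved. A union bound over an $n^{-2C}$-net finishes the proof. ∎

In particular, $\|W(v)\|\le C\Lambda$. The next lemma shows that $W(v)$ has few eigenvalues outside the semicircle, at every point $v$.

**Lemma 3.2.** There is a deterministic sequence $\varepsilon_d\to0$ for which the following holds w.h.p.

1. $\bar\lambda_r(\pm W(v))\le2\sigma+\varepsilon_d$ for all unit $v$.
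2. Let $\widehat W(v)$ be obtained by clipping the eigenvalues of $W(v)$ to $[-2\sigma-\varepsilon_d,2\sigma+\varepsilon_d]$. For each fixed $p$, uniformly over unit vectors $v_1,\dots,v_p$,
$$\frac1N\operatorname{Tr}\widehat W(v_1)\cdots\widehat W(v_p)=\sum_{\mathcal P\in NC_2(p)}\ \prod_{\{a,a'\}\in\mathcal P}\sigma^2\langle v_a,v_{a'}\rangle^{k-2}+o(1),$$
where $NC_2(p)$ is the set of non-crossing pairings of $[p]$.

*Proof.* Fix $v_1,\dots,v_p$. Condition on the labels and on the projections of the $g_i$ onto the span of these vectors. Let $\mathsf D_a=\operatorname{diag}(y_i\tilde h_k''(\langle g_i,v_a\rangle))$, so that $\|\mathsf D_a\|\le\log^Cd$. The compression of $W(v_a)$ to the complement of the span is

$$W_a=(nN)^{-1/2}\big(G^\top\mathsf D_aG-(\operatorname{Tr}\mathsf D_a)I\big),$$

where $G$ is an independent standard Gaussian matrix.

Outside an event of probability $\exp(-n/\log^Cd)$, we have $n^{-1}\operatorname{Tr}\mathsf D_a\mathsf D_{a'}=\sigma^2\langle v_a,v_{a'}\rangle^{k-2}+o(1)$, and $G$ lies in the convex set $\{\max_a\|\mathsf D_aG\|\le3\sigma\sqrt n\}$. On this set, $G\mapsto W_a$ is $CN^{-1/2}$-Lipschitz in Frobenius norm. We apply Gaussian concentration to Lipschitz extensions from this set.

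*Part 1.* Gordon's min–max inequality [16, 25] states the following for compact index sets and continuous $\psi$. The upper tail of $\max_{e,w}\min_\xi\{\xi^\top Ge+\psi(e,w,\xi)\}$ is at most twice that of the same expression with $\xi^\top Ge$ replaced by $\|e\|\gamma^\top\xi+\|\xi\|\gamma'^\top e$. Here $\gamma,\gamma'$ are independent standard Gaussian vectors.

Take $\|e\|=1$ and $\psi=w^\top\mathsf D_aw-\xi^\top w$. Let the radius of the ball containing $\xi$ tend to infinity, and then the radius of the ball containing $w$. This compares $\lambda_1(G^\top\mathsf D_aG)$ with

$$\max_{\|w-\gamma\|\le\|\gamma'\|}w^\top\mathsf D_aw\le\gamma^\top\mathsf D_a\gamma+2\|\mathsf D_a\gamma\|\|\gamma'\|+\|\mathsf D_a\|\|\gamma'\|^2=\operatorname{Tr}\mathsf D_a+(2\sigma+o_P(1))\sqrt{nN}.$$

The same applies to $-\mathsf D_a$, so $\|W_a\|\le2\sigma+o_P(1)$.

Take $p=1$. The function $\bar\lambda_r$ is $r^{-1/2}$-Lipschitz in Frobenius norm. If $\varepsilon_d\to0$ slowly enough, the event $\bar\lambda_r(\pm W(v_1))>2\sigma+\varepsilon_d/2$ therefore has probability at most $\exp(-cd\log^{3/2}d)$. A polynomially fine net proves part 1. For general $p$, concentration also shows that clipping leaves $W_a$ unchanged with probability $1-e^{-\sqrt d}$.

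*Part 2.* Clipping is $1$-Lipschitz in Frobenius norm. Replacing $W(v_a)$ by $W_a$ therefore changes the normalized trace by $O(\Lambda/\sqrt N)$. The resulting trace is $C/N$-Lipschitz in $G$, so it concentrates well enough for a union bound over a net of $p$-tuples.

Up to $o(1)$, its mean is $N^{-1}\mathbb E\operatorname{Tr}W_1\cdots W_p$. Expand this by Wick's formula. A pairing with $l$ column-index loops and $j$ row-index cycles contributes $O_\prec\big(N^{l+j-p-1}(N/n)^{p/2-j}\big)$. Centering removes cycles of length one, so $j\le p/2$. Euler's formula gives $l+j\le p+1$. Both are equalities exactly for the planar terms indexed by $NC_2(p)$, and these give the stated sum. ∎

### 3.3 The response function

Write $q_{ts}=\langle u_t,u_s\rangle$, and define

$$\partial_t\widehat U(t,s)=(\widehat W(u_t)-\mu_tI)\,\widehat U(t,s),\qquad\widehat U(s,s)=I,\qquad R(t,s)=\frac1N\operatorname{Tr}\widehat U(t,s).$$

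Then

$$|R(t,s)|\le\|\widehat U(t,s)\|\le\exp\int_s^t(2\sigma+\varepsilon_d-\mu).\tag{3.5}$$

Apply Lemma 3.2 to each term of the Dyson series, which converges uniformly on bounded intervals. For each fixed $L$, uniformly over $0\le t-s\le L$ and over all curves,

$$R(t,s)=e^{-\int_s^t\mu}\,\big(Q(t,s)+o(1)\big),\tag{3.6}$$

$$Q(t,s)=\sum_{p\ge0}\int_{s<\tau_1<\dots<\tau_p<t}\ \sum_{\mathcal P\in NC_2(p)}\ \prod_{\{a,a'\}\in\mathcal P}\sigma^2q_{\tau_a\tau_{a'}}^{k-2}\,d\tau .$$

We have $|Q(t,s)|\le S(t-s)$, with equality when $q\equiv1$. For bounded $t-s$, $Q$ is Lipschitz in $q$ for the supremum norm.

Let $Q_+$ be the same sum with $q^{k-2}$ replaced by its positive part. Then $Q_+\ge1$. Keeping only the pairings in which no pair straddles $s'$ gives

$$Q_+(t,s)\ge Q_+(t,s')\,Q_+(s',s),\qquad s\le s'\le t.\tag{3.7}$$

A superscript $\circ$ denotes the corresponding quantity for the null flow.

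## 4 Long-time analysis near the equator

### 4.1 Dynamical cavity estimates

Let $V$ be smooth and homogeneous of degree zero, and let $v_0$ be a unit vector.

**Definition 4.1.** A *guide* for $(V,v_0)$ is a pair $(\bar v,U)$ constructed as follows.

- Choose $0=s_0<\dots<s_J\le T+\log d$ in $n^{-5}\mathbb Z$, with $J\le\log^2d$. These times cut the time axis into cells.
- Start from $\bar v_0=v_0$, and solve $\dot{\bar v}=\nabla V(\bar v)$ inside each cell.
- Let $U_j$ be the Jacobian of this flow across the cell ending at $s_j$. Let $\Pi_j$ be the projection onto its $r$ leading left singular vectors.
- Choose $a_j$ in a fixed $n^{-5}$-net of the unit ball of the range of $\Pi_j$, and set $\bar v_{s_j}=(I-\Pi_j)\bar v_{s_j-}+a_j$.
- Let $U(t,s)$ solve $\partial_tU=\nabla^2V(\bar v_t)U$ with $U(s,s)=I$. It is multiplied on the left by $I-\Pi_j$ at each $s_j\in(s,t]$.

A guide is stopped if $\|\bar v\|$ leaves $[1/2,2]$.

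There are at most $\exp(CJr\log n)\le\exp(\log^6d)$ guides, and the family depends only on $(V,v_0)$. This gives the following principle.

**(U)** Consider randomness independent of $(V,v_0)$. Suppose an estimate involving boundedly many fixed vectors and matrices holds with probability $1-\exp(-\log^7d)$. Then w.h.p. it holds simultaneously at the values $\bar v_t$ and $U(t,s)$ of all guides at all times.

This is a union bound over guides and grid times. Between grid times, the objects we use change by a relative amount $O(n^{-4})$. When applying (U), we normalize $\bar v_t$ to unit length. By homogeneity, this costs a relative error $O(|\,\|\bar v_t\|-1|)$.

**Lemma 4.2.** Let $v_t$, $0\le t\le T'\le T+\log d$, be a curve on the unit sphere that starts at $v_0$ and satisfies $\dot v=\nabla V(v)+f$. Put $A_t=\nabla^2V(v_t)$ and $f_t^\star=n^{-2}+\sup_{s\le t}\|f_s\|$. Suppose that, for some choice of cells and some fixed $c>0$:

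1. $\int_s^t\lambda_1(A)\le o(\log d)$ whenever $s<t$ lie in the same cell;
2. $\int_s^t\bar\lambda_r(A)\le o(\log d)$ for all $s<t$;
3. $f^\star_{T'}\le d^{-2c}$, and $\|\nabla^2V(v')-A_t\|\le d^{-c}$ whenever $\|v'-v_t\|\le d^cf_t^\star$.

Then there is a guide with these cells for which $\|U(t,s)\|\prec1$, and $\Delta=v-\bar v$ satisfies $\|\Delta_t\|\prec f_t^\star$. Moreover,

$$\Delta_t=\int_0^tU(t,s)(f_s+e_s)\,ds+O_\prec(n^{-5}),\qquad e_s=\nabla V(v_s)-\nabla V(\bar v_s)-\nabla^2V(\bar v_s)\Delta_s .\tag{4.1}$$

*Proof.* Choose $a_j$ nearest to $\Pi_jv_{s_j}$. Then $\Delta_{s_j}=(I-\Pi_j)\Delta_{s_j-}+O(n^{-5})$. Inside the cells, $\dot\Delta=\nabla^2V(\bar v)\Delta+f+e$.

Suppose that $\|\Delta_s\|\le d^cf_s^\star$ for all $s<t$. Condition 3 gives $\|e_s\|\le2f_s^\star$. It also allows us to replace $A_s$ by $\nabla^2V(\bar v_s)$ in conditions 1 and 2.

The product of the $r$ largest singular values of $U_j$ is the norm of its $r$th exterior power. The generator of that exterior power has largest eigenvalue $r\bar\lambda_r(\nabla^2V(\bar v))$. Hence

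$$\|(I-\Pi_j)U_j\|\le\|\wedge^rU_j\|^{1/r}\le\exp\int_{s_{j-1}}^{s_j}\bar\lambda_r(\nabla^2V(\bar v)).$$

Multiply these bounds over the complete cells of a time interval, and use condition 1 on the two incomplete cells. This gives $\|U\|\prec1$ up to time $t$.

Duhamel's formula now gives (4.1), and therefore $\|\Delta_t\|\prec f_t^\star$. This is smaller than $d^cf_t^\star/2$, so the supposition can never fail. ∎

Duhamel's formula also compares $U$ with $\widehat U$. Whenever both have norm $O_\prec(1)$,

$$\frac1N\operatorname{Tr}U(t,s)-R(t,s)\prec\frac1N+\frac1N\int_s^t\big\|\nabla^2V(\bar v_\tau)-\widehat W(u_\tau)+\mu_\tau I\big\|_*\,d\tau.\tag{4.2}$$

The first term accounts for the projections, whose total rank is $Jr$. When $V$ is defined on $\mathbb R^d$, we extend $\widehat W$ by zero.

### 4.2 Marginality and time translation invariance

We need one positivity fact. It is trivial for even $k$. For odd $k$ it is proved in Section 5.2, using only Sections 3 and 4.1.

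**Lemma 4.3.** For each fixed $t'$, $\inf_{s,t\le t'}(q^\circ_{ts})^{k-2}\ge-o_P(1)$.

The bulk spectrum of $\nabla^2H_0(u_t)$ ends at $2\sigma-\mu_t$. We now show that this edge approaches zero and stays there.

**Proposition 4.4.** W.h.p. $\mu_t\le2\sigma+o(1)$ and $H_2(u_t)\prec\varrho^{1/2}$ on $[0,T]$. For each $\varepsilon>0$ there is a constant $t_0$ such that, for large $d$, with probability at least $1-\varepsilon$,

$$\inf_{t_0\le t\le T}\mu_t\ge2\sigma-\varepsilon,\qquad\int_{t_0}^T\|\dot u\|^2\le\varepsilon .$$

*Proof.* **Step 1: the lower bound.** Fix $t$. Let $\mathcal J_t$ be the Jacobian of $u_0\mapsto u_t^\circ$. The divergence theorem on the sphere gives

$$\mathbb E_{u_0}\operatorname{Tr}(P_{u_0}\mathcal J_t)=(N-1)\,\mathbb E_{u_0}\langle u_t^\circ,u_0\rangle\le N.$$

Work on the event $\mathcal E$ of Lemmas 3.1 and 3.2, which depends only on the data. There $\|\mathcal J_t\|\le e^{\Lambda t}$, and $W-\widehat W$ has rank at most $2r$. So (4.2) gives $N^{-1}\operatorname{Tr}(P_{u_0}\mathcal J_t)=R^\circ(t,0)+o(1)$.

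The event $\mu_0<-1$ contributes at most $d^{-1+o(1)}$ to the expectation. On its complement, $R^\circ(t,0)$ is bounded. By (3.6) and Lemma 4.3,

$$\mathbb E\Big[\mathbf 1_{\mathcal E}\mathbf 1_{\{\mu_0\ge-1\}}\,e^{-\int_0^t\mu^\circ}Q_+^\circ(t,0)\Big]\le1+o(1).\tag{4.3}$$

Choose $\gamma<1$ and $L$ such that $S(\gamma L)\ge e^{(2\sigma-\varepsilon/2)L}$. Suppose that $\mu_0\ge-1$ and $\mu_t^\circ\le2\sigma-\varepsilon$. Since $\dot\mu^\circ=k\|\dot u^\circ\|^2$, we have $\int_0^t\|\dot u^\circ\|^2\le C$.

Cut $[0,t]$ into windows of length $L$. By Cauchy–Schwarz, in all but $C_\varepsilon$ of them every pair of times satisfies $(q^\circ)^{k-2}\ge\gamma^2$. On such a window, $Q_+^\circ\ge S(\gamma L)$. By (3.7), the random variable in (4.3) is then at least $c_\varepsilon e^{\varepsilon t/2}$. Markov's inequality yields

$$\limsup_{d\to\infty}\mathbb P(\mu_t^\circ\le2\sigma-\varepsilon)\le C_\varepsilon e^{-\varepsilon t/2}.$$

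With (3.3) and (3.4), this proves the lower bound on $\mu$, up to time $T+\log d$. In particular, w.h.p.

$$\int_0^{T+\log d}(2\sigma+\varepsilon_d-\mu_t)_+\,dt=o(\log d).\tag{4.4}$$

**Step 2: a cavity formula.** We claim that, for $t\le T+\log d$,

$$\mu_t=k^2\int_0^tq_{ts}^{k-1}R(t,s)\,ds+O_\prec(\varrho^{1/2}),\qquad H_2(u_t)\prec\varrho^{1/2}.\tag{4.5}$$

For a large block $B$, apply Lemma 4.2 to $u$, with $V=H_0-H_0^B$ and cells of length $t_1$. Here $f=\nabla H_0^B(u)+O(\Lambda\varrho)$, so $f^\star\prec\varrho^{1/2}$. Conditions 1 and 3 follow from Lemma 3.1. Lemmas 3.1 and 3.2 give $\bar\lambda_r(A_t)\le2\sigma-\mu_t+o(1)$, so condition 2 follows from (4.4). Lemma 3.1 also gives $\|e_s\|\prec\varrho$. Therefore (4.1) and (4.2) become

$$\Delta_t=\int_0^tU(t,s)\nabla H_0^B(\bar u_s)\,ds+O_\prec(\varrho),\qquad\frac1N\operatorname{Tr}U(t,s)=R(t,s)+O_\prec(\varrho^{1/2}).$$

For $j\in\{0,2\}$, a Taylor expansion now gives

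$$H_j^B(u_t)=H_j^B(\bar u_t)+\int_0^t\big\langle\nabla H_j^B(\bar u_t),\,U(t,s)\nabla H_0^B(\bar u_s)\big\rangle\,ds+O_\prec(\varrho^{3/2}).\tag{4.6}$$

For fixed unit vectors $v,v'$ and a fixed matrix $U$, with probability $1-\exp(-\log^7d)$,

$$H_j^B(v)\prec N^{-1/2},\qquad\langle\nabla H_j^B(v),U\nabla H_0^B(v')\rangle=\mathbf 1_{\{j=0\}}\frac{|B|}n\,k\langle v,v'\rangle^{k-1}\frac{\operatorname{Tr}U}N+O_\prec(\|U\|N^{-1/2}).$$

The first estimate is concentration of a centered sum. The same bound holds for the components of the two gradients in $\operatorname{span}(v,v')$.

For the remaining components, condition on the $(y_i,z_i)$ and on the projections of the $g_i$ onto this span. These components are then jointly Gaussian. Their cross-covariance is the identity times

$$\frac1{nN}\binom kj^{1/2}\sum_{i\in B}y_i^2h_j(z_i)\,\tilde h_{k-j}'(\langle g_i,v\rangle)\,\tilde h_k'(\langle g_i,v'\rangle).$$

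Up to a negligible truncation error, each summand has mean $k\langle v,v'\rangle^{k-1}$ if $j=0$, and mean zero if $j=2$ by Hermite orthogonality. Since $|B|\ge N$, concentration of this sum and the Hanson–Wright inequality give the second estimate.

The guides do not depend on block $B$, so (U) lets us insert these estimates into (4.6). Summing over the at most $1/\varrho$ blocks proves (4.5).

**Step 3: the upper bound.** Suppose that $\mu_{t'}>2\sigma+\varepsilon$ for some $t'\le T$, and put $t=t'+\log d$. By (3.3), $\mu\ge2\sigma+\varepsilon/2$ on $[t',t]$. Split the integral in (4.5) into three ranges.

- By (3.5) and (4.4), the range $s\le t'$ contributes $o(1)$.
- By (3.5), the range $t'\le s\le t-L$ contributes at most $C_\varepsilon e^{-\varepsilon L/3}$.
- By (3.6), the last range contributes at most $k^2\int_0^\infty e^{-2\sigma\tau}S(\tau)\,d\tau+o(1)=k^2/\sigma+o(1)$.

Taking $L$ large gives $2\sigma\le k^2/\sigma$. This says $2k(k-1)\le k^2$, which is false for $k\ge3$. Hence $\mu_t\le2\sigma+o(1)$ on $[0,T]$. The bound on $\int\|\dot u\|^2$ follows from (3.3). ∎

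Define the kernel $K(t,s)=\kappa\sigma^2q_{ts}^{k-2}R(t,s)$.

**Corollary 4.5 (Time translation invariance).** Fix $\beta>0$. Then $\sup_{s\le t\le T}e^{-\beta(t-s)}|R(t,s)|=O_P(1)$. For each $\varepsilon>0$ there is a constant $t_0$ such that, for large $d$, with probability at least $1-\varepsilon$,

$$|\mu_t-2\sigma|+\int_0^t|K(t,s)-K_\infty(t-s)|\,e^{-\beta(t-s)}\,ds\le\varepsilon,\qquad t_0\le t\le T.\tag{4.7}$$

*Proof.* With probability close to one, $\mu\ge2\sigma-\beta/3$ after a constant time. Then (3.5) gives $|R(t,s)|\le Ce^{\beta(t-s)/2}$, which proves the first claim.

Choose $L$ so that lags larger than $L$ contribute at most $\varepsilon/2$ to (4.7). By Proposition 4.4, for large $t_0$ the quantities $\mu$ and $q$ are as close as we wish to $2\sigma$ and $1$ on every window $[t-L,t]$ with $t\ge t_0$. Now apply (3.6). ∎

### 4.3 Descent and delocalization

Say that *escape occurs* if $|m_{T_*}|=\varrho$ and $m_{T_*}^k>0$. Put $T'=T\wedge T_M$ in that case, and $T'=T_*$ otherwise.

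**Lemma 4.6.** The following holds w.h.p.

1. Fix a partition of $[n]$ into sets of size at most $d^{1/4}$. For each of its sets $B$, Lemma 4.2 applies to $\theta$ on $[0,T']$, with $V=F-F^B$ and $f^\star\prec|B|n^{-1/2}$. For $t\le T_*$, the resulting guide satisfies $N^{-1}\operatorname{Tr}U(t,s)=R(t,s)+O_\prec(\varrho)$.
2. $T_M>T'$.
3. If escape occurs and $T_*+1\le T$, then $\min_\pm\|\theta_t\mp\theta^*\|\le C\Lambda/D$ for all $t\ge T_*+1$.

*Proof.* Suppose first that escape occurs. Let $\vartheta$ be the angle between $\theta_t$ and $\operatorname{sign}(m_{T_*})\theta^*$. On $[T_*,T_M]$,

$$\dot\vartheta=-kc_kD\cos^{k-1}\vartheta\,\sin\vartheta+O(\Lambda).$$

For $C\Lambda/D\le\vartheta\le\arccos\varrho$, the main term is at least twice the error. So $\vartheta$ falls to $C\Lambda/D$ within time $C(\varrho^{2-k}+\log d)/D\le D^{-1/2}$, and stays below that level until $T_M$. During this descent, $\int\pi\,dt\le C\int d\vartheta/\cos\vartheta\le C\log d$. Afterwards $\pi_t\le C\Lambda$. Whether or not escape occurs, we therefore have

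$$\int_0^{T'}\pi_t\,dt\le C\Lambda\log d.\tag{4.8}$$

*Part 1.* Since $\|\sum_{i\in B}x_ix_i^\top\|\le Cd$, we have $\|\nabla F^B\|\prec|B|n^{-1/2}$ and $\|\nabla^2F^B\|\prec1/D$. Direct differentiation gives

$$A_t=\nabla^2\Xi(\theta_t)-kc_kDm_t^kP_{\theta_t}+E_t+O_\prec(1/D),\qquad\operatorname{rank}E_t\le2,\quad\|E_t\|\le C\pi_t .$$

The second term has norm at most $C\varrho^2\pi_t$ before $T_*$, and it is negative semidefinite after $T_*$. Hence $\lambda_1(A_t)\le C(\Lambda+\pi_t)$. By (4.8), we can choose at most $\log^2d$ cells on each of which this bound has integral at most $2$. This is condition 1.

Before $T_*$, Lemma 3.1(2) lets us replace $\nabla^2\Xi(\theta_t)$ by $\nabla^2\Xi(u_t)$, whose compression to $\mathbb R^N$ is $\nabla^2H_0(u_t)$. So $\nabla^2\Xi(\theta_t)$ equals $W(u_t)-\mu_tI$, up to a matrix of norm $O_\prec(\varrho)$ and a matrix of bounded rank and norm $O(\Lambda)$. Consequently,

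$$\bar\lambda_r(A_t)\le2\sigma-\mu_t+o(1)+C\pi_t/r,\qquad t\le T_* .$$

During the short descent, $\bar\lambda_r(A_t)\le C\Lambda+C\pi_t/r$. After the descent it is negative. Condition 2 now follows from (4.4) and (4.8).

Condition 3 holds because $\|\nabla^2V(v')-A_t\|\prec D\|v'-\theta_t\|+1/D$ and $Df^\star\prec d^{-1/4}$. The trace estimate follows from (4.2) and the description of $A_t$ above.

*Part 2.* Use part 1 with singletons $B=\{i\}$. The guides are independent of $x_i$, so (U) gives $|\langle x_i,\bar\theta_t\rangle|\le\log^4d$. Also $|\langle x_i,\Delta_t\rangle|\prec\sqrt{d/n}$. Hence $\max_i|\langle x_i,\theta_t\rangle|\le\log^4d+1<M$ on $[0,T']$.

*Part 3.* On a cap of small constant radius around $\operatorname{sign}(m_{T_*})\theta^*$, the spherical Hessian of $F$ is at most $-cD$. Moreover, $F$ has an interior maximizer $\hat\theta$ in this cap. The distance from $\theta_t$ to $\hat\theta$ contracts at rate $cD$, up to the forcing $n^{-2}$. It is therefore at most $1/n$ on $[T_*+1,T_M]$.

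On that interval each $\langle x_i,\theta_t\rangle$ varies by $o(1)$. The bound from part 2 then forces $T_M=\infty$, and the bound on $\vartheta$ holds at all later times. ∎

## 5 Proof of the overlap equation

**Proposition 5.1.** For $t\le T_*$,

$$\dot m_t=(p_t-\mu_t)m_t+\int_0^tK(t,s)\,m_s\,ds+\zeta_t+O_\prec\big(\varrho^{1/2}(m_t^\star+\varsigma)\big),\tag{5.1}$$

where $\sup_{t\le T_*}e^{-\beta t}|\zeta_t|=O_P(\varsigma)$ for every $\beta>0$. On each bounded time interval:

- in the even case, $\zeta_t=H_1(u_t^\circ)$;
- in the odd case, $\zeta_t\ge\varsigma\big(c_0t^2\mathbf 1_{\{t\le c_0\}}-o_P(1)\big)$ for a constant $c_0\in(0,1)$.

By (3.1) and Proposition 4.4, it suffices to prove

$$H_1(u_t)=\int_0^tK(t,s)\,m_s\,ds+\zeta_t+O_\prec\big(\varrho\,(m_t^\star+\varsigma)\big)\tag{5.2}$$

with $\zeta$ as described.

### 5.1 Even degree

Condition on $\theta_0$ and on all $(g_i,y_i,|z_i|)$. The signs $\mathsf s_i=\operatorname{sign}(z_i)$ are then independent and uniform, and $H_0$ does not depend on them.

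Apply Lemma 4.2 to $u$, with $V=H_0$ and cells of length $t_1$. The hypotheses hold as in Step 2 of Proposition 4.4. By (3.2), $f_t^\star\prec m_t^\star+n^{-2}$. By Lemma 3.1(2), $\|e_s\|\prec\varrho\|\Delta_s\|$. A Taylor expansion and (4.1) give

$$H_1(u_t)=H_1(\bar u_t)+\int_0^t\big\langle\nabla H_1(\bar u_t),\,U(t,s)\nabla H_1(\bar u_s)\big\rangle\,m_s\,ds+O_\prec\big(\varrho\,(m_t^\star+\varsigma)\big).$$

For a fixed unit vector $v$, write $\nabla H_1(v)=\mathsf G_v\mathsf s$. The $N\times n$ matrix $\mathsf G_v$ has columns $\sqrt{k/(nN)}\,y_i|z_i|\,\tilde h_{k-1}'(\langle g_i,v\rangle)P_vg_i$. Lemma 3.1(3) gives $\|\mathsf G_v\|^2\le C/N$. So $\mathsf G_v^\top U\mathsf G_{v'}$ has Frobenius norm at most $C\|U\|N^{-1/2}$.

By the Hanson–Wright inequality and Lemma 3.1(3), with probability $1-\exp(-\log^7d)$,

$$\langle\nabla H_1(v),U\nabla H_1(v')\rangle=\operatorname{Tr}(U\mathsf G_{v'}\mathsf G_v^\top)+O_\prec(\|U\|N^{-1/2})=\kappa\sigma^2\langle v,v'\rangle^{k-2}\frac{\operatorname{Tr}U}N+O_\prec(\varrho\|U\|).$$

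Now (U) and (4.2) give (5.2), with $\zeta_t=H_1(\bar u_t)$.

It remains to bound $\zeta$. Hoeffding's inequality and (U) give $|\zeta_t|\le d^{-1/2}\log^Cd$. This is enough for $t\ge t_1$, because $e^{-\beta t_1}\log^Cd\to0$.

For $t<t_1$ we have $\bar u_t=u_t^\circ$, and

$$\sup_{t<t_1}e^{-\beta t}|\zeta_t|\le|H_1(u_0)|+\int_0^{t_1}e^{-\beta t}\,|\langle\mathsf G_{u_t^\circ}\mathsf s,\dot u_t^\circ\rangle|\,dt .$$

The expectation of the right side over the signs is at most $CN^{-1/2}\big(1+\int_0^{t_1}e^{-\beta t}\|\dot u_t^\circ\|\,dt\big)$. By Proposition 4.4 and (3.4), w.h.p. $\int_0^{t_1}\|\dot u^\circ\|^2\le C$. This proves the even case. ∎

### 5.2 Odd degree

There is no sign symmetry in this case, and a term of order $1/D$ decides the direction of escape. We compute it from the effective equation for a single sample.

Partition $[n]$ into *small blocks*, with sizes in $[D^6,2D^6]$. Since $\alpha<21/20$, we have $|B|\le d^{1/4}$ and $|B|^2n^{-1/2}\le D^{-3}$. For each block, take the guide $(\bar\theta,U)$ from Lemma 4.6. Let $\bar u_t$ be the normalized projection of $\bar\theta_t$ onto $\mathbb R^N$. Write

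$$h=h_k,\qquad\bar R=N^{-1}\operatorname{Tr}U,\qquad w_{it}=\langle g_i,u_t\rangle,\qquad\bar w_{it}=\langle g_i,\bar u_t\rangle .$$

**Lemma 5.2.** For $i\in B$ and $t\le T_*$,

$$w_{it}=\bar w_{it}+\frac{y_i}{D\sqrt{1-m_t^2}}\int_0^t\bar R(t,s)\,h'\Big(m_sz_i+\sqrt{1-m_s^2}\,w_{is}\Big)\,ds+O_\prec(D^{-3}).\tag{5.3}$$

The average over $B$ of any fixed monomial in $y_i,z_i,\bar w_{it},\bar w_{is},\bar w_{is'}$ equals its expectation, computed with the guide held fixed, up to $O_\prec(D^{-3})$.

On bounded time intervals, the same statements hold for the null flow, with $m\equiv0$, guides for $H_0-H_0^B$, and $\bar R=R^\circ+o(1)$.

*Proof.* Pair (4.1) with $x_i$, and put $\xi=U(t,s)^\top x_i$. By (U),

$$\langle x_i,\xi\rangle=\operatorname{Tr}U(t,s)+O_\prec(\sqrt d),\qquad\|\xi\|+\max_{l\ne i}|\langle x_l,\xi\rangle|\prec\sqrt d .$$

Therefore

$$\langle\xi,\nabla F^B(\theta_s)\rangle=D^{-1}y_i\,\bar R(t,s)\,\tilde h_k'(\langle x_i,\theta_s\rangle)+O_\prec(|B|n^{-1/2}).$$

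Consider the third derivative of $\theta\mapsto\tilde h_k(\langle x,\theta\rangle/\|\theta\|)$ near the sphere. In directions $v_1,v_2,v_3$, it is at most $\log^Cd\cdot\prod_a(|\langle x,v_a\rangle|+\|v_a\|)$. Since $\|\sum_lx_lx_l^\top\|\le Cn$, the Taylor remainder satisfies

$$\langle\xi,e_s\rangle\prec\frac{\sqrt d}{\sqrt{nN}}\sum_{l\notin B}\big(\langle x_l,\Delta_s\rangle^2+\|\Delta_s\|^2\big)\prec\sqrt n\,\|\Delta_s\|^2\prec|B|^2n^{-1/2}\le D^{-3}.$$

These two estimates give $\langle x_i,\theta_t-\bar\theta_t\rangle$ up to $O_\prec(D^{-3})$. Since $\|\Delta_t\|\prec D^{-3}$ and $|z_i|+|\bar w_{it}|\prec1$, the result can be rewritten as (5.3). The cutoff is inactive before $T_*$. The statement about averages follows from (U) and Hoeffding's inequality, after truncating the Gaussian variables at $\log^4d$.

For the null flow on a bounded interval, Lemma 4.2 applies with a single cell, because $\Lambda=o(\log d)$. The argument above gives (5.3) with $\tilde h_k'$ in place of $h'$. That identity implies $|w_{it}|\le\log^4d+1$, so the cutoff is again inactive. Finally, (4.2) gives $\bar R=R^\circ+o(1)$. ∎

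*Proof of Lemma 4.3 for odd $k$.* All quantities in this proof refer to the null flow. For $t\ge s$,

$$\partial_tq_{ts}=\frac Dn\sum_iy_ih'(w_{it})(w_{is}-q_{ts}w_{it}).$$

Insert (5.3) to first order in $1/D$, and average over each block. The term of order $D$ is $o(1)$, because $\bar w_s-\langle\bar u_t,\bar u_s\rangle\bar w_t$ is centered and independent of $\bar w_t$. Gaussian integration by parts in the next term gives

$$\partial_tq_{ts}=-\nu_tq_{ts}+\sigma^2\int_0^tR(t,\tau)\,q_{t\tau}^{k-2}q_{s\tau}\,d\tau+k\int_0^sR(s,\tau)\,q_{t\tau}^{k-1}\,d\tau+o(1).$$

Here $\nu_t=k^2\int_0^tR(t,\tau)q_{t\tau}^{k-1}d\tau$, which is bounded by (3.5).

Let $\psi_t=\sup_{s,s'\le t}(q_{ss'})_-$. By (3.6) and the Lipschitz property of $Q$, we have $R\ge-C\psi_t-o(1)$ up to time $t$. The same lower bound therefore holds for both integrals. Since $q_{ss}=1$, integration gives $\psi_t\le C\int_0^t\psi+o(1)$. Gronwall's inequality yields $\psi_{t'}=o(1)$. ∎

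*Proof of Proposition 5.1 for odd $k$.* Drop the index $i$, and set

$$I_1(t)=\int_0^t\bar R(t,s)\,h'(\bar w_s)\,ds,\qquad I_2(t)=\int_0^t\bar R(t,s)\,h''(\bar w_s)\,I_1(s)\,ds .$$

Iterating (5.3) twice gives

$$w_t=\bar w_t+\frac yDI_1(t)+\frac{yz}D\int_0^t\bar R(t,s)\,h''(\bar w_s)\,m_s\,ds+\frac{y^2}{D^2}I_2(t)+O_\prec\Big(\frac{(m_t^\star+D^{-1})^2}D\Big).$$

Substitute this into $H_1(u_t)=\frac Dn\sum_iy_iz_ih'(w_{it})$, and average over each block. With the guide fixed, $\bar w$ is independent of $(y,z)$, and

$$\mathbb Eh'(\bar w_t)=0,\qquad\mathbb E[h''(\bar w_t)h'(\bar w_s)]=0,\qquad\mathbb E[h''(\bar w_t)h''(\bar w_s)]=\sigma^2\langle\bar u_t,\bar u_s\rangle^{k-2}.$$

By Lemma 4.6, we may then replace $(\bar u,\bar R)$ by $(u,R)$. This gives (5.2) with

$$\zeta_t=\frac{\mathbb E[zy^3]}D\;\mathbb E\Big[h''(\bar w_t)I_2(t)+\tfrac12h'''(\bar w_t)I_1(t)^2\Big].$$

In this last expression, $I_1$ and $I_2$ are formed with $R$, and the expectation is over a centered Gaussian process $\bar w$ with covariance $q$. The weighted bound on $\zeta$ follows from the first claim of Corollary 4.5.

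The expectation is a sum of two double integrals. Each integrand is the product of two responses and the expectation of three Hermite polynomials, of degrees $(k-2,k-2,k-1)$ or $(k-3,k-1,k-1)$. For odd $k$, these degrees have an even sum and satisfy the triangle inequalities. By the diagram formula, each expectation is then a positive constant times a monomial in the overlaps.

Lemma 4.3, (3.4) and (3.6) now give $D\zeta_t\ge-o_P(1)$ on bounded intervals. On a sufficiently short initial interval, $q$ and $R$ are at least $1/2$, by (3.3), (3.6) and the upper bound on $\mu$. There $D\zeta_t\ge ct^2$. ∎

## 6 Proof of the recovery theorem (Theorem 2.4)

Fix $\beta>0$ and a small $\varepsilon>0$. We will discard events of total probability $O(\varepsilon)$. Since $\varepsilon$ can be taken arbitrarily small, the conclusions hold w.h.p. Derivatives at hitting times are left derivatives. We set $m_t=0$ for $t<0$, and write

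$$\|m\|_t=\sup_{s\le t}e^{\beta(t-s)}|m_s| .$$

Choose $t_0\ge2$ as in Corollary 4.5, large enough that $\int_{t_0-1}^\infty K_\infty\le\varepsilon$. By Proposition 5.1, there is a constant $C_0$ such that

$$|m_0|\le C_0\varsigma,\qquad|\dot m_t-p_tm_t|\le C_0(m_t^\star+\varsigma)\quad\text{for }t\le(t_0+1)\wedge T_* .\tag{6.1}$$

Moreover, for every sufficiently large constant $Z$ and all $t_0\le t\le T_*$,

$$\dot m_t=(p_t-2\sigma)m_t+(K_\infty*m)_t+e_t,\qquad|e_t|\le2\varepsilon\|m\|_t+\varepsilon Z\varsigma e^{\beta t}.\tag{6.2}$$

Let $t_e$ be the first time in $[0,T_*]$ at which $|m_t|=Z\varsigma e^{\beta t}$, with $t_e=\infty$ if there is none. For $t\ge t_e\vee t_0$, (6.2) gives $|e_t|\le3\varepsilon\|m\|_t$.

If $k\ge4$, then $D\varsigma^{k-2}\le d^{-c}$. So $p_t=o(1)$ before $t_e$ on any bounded interval. Gronwall's inequality applied to (6.1) then gives $t_e>t_0$ for large $Z$.

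Note finally that $b_*$ was defined so that $\varsigma d^{\lambda b_*}=D^{-1/(k-2)}d^{o(1)}$.

### 6.1 Upper bound on the overlap

Consider case 2 or case 3 of the theorem. In both cases $k\ge4$. Choose $\beta>\lambda$ so close to $\lambda$ that $D(\varsigma d^{\beta b})^{k-2}\le d^{-c}$. Then $p_t=o(1)$ up to $t_e\wedge T_*$.

If $t_e$ were finite, (6.2) at time $t_e$ would give

$$\beta\le\frac{d}{dt}\log|m_t|\le-2\sigma+\widehat K(\beta)+4\varepsilon .$$

By Section 2.3, this is false for small $\varepsilon$. Thus $|m_t|\le Z\varsigma e^{\beta t}$ on $[0,T_*]$. Together with Lemma 4.6(2), this forces $T_*=T$.

Letting $\beta\downarrow\lambda$ proves part 3 and the upper bound in part 2. In addition, Proposition 4.4 gives $F(\theta_T)=H_0(u_T)+o_P(1)\to2\sigma/k$. This is the statement about the loss.

### 6.2 Exponential growth and escape

Now let $\kappa>2$. Take $\beta=\lambda/2$, and fix $\lambda'\in(\beta,\lambda)$.

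**Step 1: the time $t_e$ is bounded.** Define the nonnegative kernel

$$K_+(t,s)=\kappa\sigma^2\big((q_{ts}^\circ)^{k-2}\big)_+\,e^{-\int_s^t\mu^\circ}\,Q_+^\circ(t,s).$$

By (3.4), (3.6) and Lemma 4.3, we have $K=K_++o_P(1)$ and $\mu=\mu^\circ+o_P(1)$ on bounded intervals. Let $\phi$ solve

$$\dot\phi_t=-\mu_t^\circ\phi_t+\int_0^tK_+(t,s)\,\phi_s\,ds+\iota_t .$$

In the even case we take $\phi_0=1$ and $\iota=0$. In the odd case we take $\phi_0=0$ and $\iota_t=c_0t^2\mathbf 1_{\{t\le c_0\}}$. In both cases $\phi\ge0$, and $\phi$ is bounded below by a positive constant on $[1,t_0]$.

Fix $t'>t_0$. Suppose that $e^{-3\lambda t/4}\phi_t$, considered for $t\ge1$, attains a running minimum at some $t\in(t_0,t']$. At that time $\dot\phi_t\le\frac34\lambda\phi_t$. On the other hand, (4.7) gives

$$\dot\phi_t\ge\big(\widehat K(3\lambda/4)-2\sigma-3\varepsilon\big)\phi_t\ge(\lambda-3\varepsilon)\phi_t .$$

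This is a contradiction for small $\varepsilon$. Hence $\phi_{t'}\ge ce^{3\lambda t'/4}$, with $c$ independent of $t'$.

If $t_e>t'$, then also $T_*>t'$, by Lemma 4.6(2). We now compare (5.1) with the equation for $\phi$ on $[0,t_e\wedge t']$.

- *Even case.* Here $m_t=m_0\phi_t+\xi_t+o_P(\varsigma)$, where $\xi$ solves the same linear equation with forcing $H_1(u^\circ)$ and $\xi_0=0$. The pair $(\phi,\xi)$ depends only on the data and $u_0$, so it is independent of $m_0$. The variable $m_0/\varsigma$ has a bounded density. Hence $t_e>t'$ has probability at most $CZe^{-\lambda t'/4}+O(\varepsilon)$.
- *Odd case.* Here $p_tm_t\ge0$ and $m_0=o_P(\varsigma)$. Since $K_+\ge0$, comparison gives $m_t\ge\varsigma\phi_t-o_P(\varsigma)$.

In both cases, a large constant $t'$ ensures that $t_e\le t'$. In the odd case we also obtain $m_{t_e}>0$, and $m\ge-o(\varsigma)$ before $t_e$. In the even case we may assume $m_{t_e}>0$ by changing the sign of $\theta^*$. Write $m_e=m_{t_e}$, so that $m_e\asymp\varsigma$.

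The possibility $t_e\le t_0$ arises only for $k=3$. Then $p_{t_e}\ge cZ$. For large $Z$, (6.1) gives $\dot m\ge pm/2$ from time $t_e$ on, and hence $T_*\le t_e+1$. Also $\int_0^{T_*}\pi=O(\log d)$, so escape occurs and Lemma 4.6(3) proves part 1. From now on, assume $t_e>t_0$.

**Step 2: an invariant cone.** Define

$$\ell(\tau)=\int_0^\infty e^{-\lambda s}K_\infty(\tau+s)\,ds,\qquad Y=m+\ell*m .$$

The function $\ell$ is positive, decreasing and integrable. It satisfies $\ell'=\lambda\ell-K_\infty$ and $\ell(0)=\widehat K(\lambda)=\lambda+2\sigma$. Equation (6.2) therefore gives the two identities

$$\dot Y_t=\lambda Y_t+p_tm_t+e_t,\qquad\dot m_t=\dot Y_t+\int_0^\infty|\ell'(\tau)|\,(m_{t-\tau}-m_t)\,d\tau.\tag{6.3}$$

Put $C_1=8+8\|\ell\|_{L^1}$. We may assume that $\varepsilon$ was chosen with $8\varepsilon C_1\le\lambda-\lambda'$.

We first check that $Y_{t_e}\ge m_e/4$. In the odd case this follows from $m\ge-o(\varsigma)$. In the even case, the integral in (6.3) is nonpositive at $t_e$, and $p_{t_e}=o(1)$. So $\beta m_e\le\dot m_{t_e}\le\lambda Y_{t_e}+4\varepsilon m_e$, which gives the bound.

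Next we claim that, on $[t_e,T_*]$,

$$m_t>-2m_e,\qquad\|m\|_t<2C_1Y_t .\tag{6.4}$$

Both inequalities hold at $t_e$. Consider the interval up to the first time at which one of them fails.

When $m_t<0$ on this interval, the term $p_tm_t$ is $o(m_e)$ in the even case and nonnegative in the odd case. Hence

$$\dot Y_t\ge\lambda Y_t+p_t(m_t)_+-4\varepsilon\|m\|_t\ge\lambda'Y_t+p_t(m_t)_+ .\tag{6.5}$$

In particular, $Y_t\ge\frac14m_ee^{\lambda'(t-t_e)}$, and $e^{-\beta t}Y_t$ is increasing. The definition of $Y$ gives $-2m_e\le m_t\le Y_t+2m_e\|\ell\|_{L^1}$. It follows that $|m_t|\le C_1Y_t$, and then that $\|m\|_t\le C_1Y_t$. So the second inequality in (6.4) cannot fail.

If $m_t$ reached $-2m_e$, the integral in (6.3) would be nonnegative at that time. We would then have $\dot m_t>0$, which is impossible at a first downward hit. This proves (6.4).

Combining (6.3), (6.4) and (6.5), we obtain on $[t_e,T_*]$

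$$\dot m_t\ge p_t(m_t)_++\tfrac14\lambda'm_ee^{\lambda'(t-t_e)}-\ell(0)(m_t+2m_e).\tag{6.6}$$

Dropping the first term and integrating gives

$$m_t+2m_e\ge c\,m_ee^{\lambda'(t-t_e)}.\tag{6.7}$$

If $b<b_*$, then $T_*=T$ by Section 6.1. Letting $\lambda'\uparrow\lambda$ in (6.7) proves the lower bound in part 2.

**Step 3: the population drift takes over.** Let $b>b_*$, and take $\lambda'$ with $b_*\lambda/\lambda'<b$. Let $t_2$ be the first time at which both $m_t\ge2m_e$ and $p_t\ge4\ell(0)$. By (6.7),

$$t_2\wedge T_*\le\big(b_*\lambda/\lambda'+o(1)\big)\log d .$$

Before $t_2$ we have $\pi_t\le C$. After $t_2$, (6.6) gives $\dot m\ge pm/2$. This inequality persists because $p$ is increasing in $m$ on $[0,\varrho]$.

Since $p\asymp Dm^{k-2}$, integrating $\dot m\ge pm/2$ shows that $T_*\le t_2+O(1)$ and $\int_0^{T_*}\pi=O(\log d)$. In particular, $T_*+1\le T$. Also $T_*<T_M$, by Lemma 4.6(2).

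The only stopping rule that remains is $m_{T_*}=\varrho$, so escape occurs. Lemma 4.6(3) now gives

$$\sup_{t\ge T}\ \min_\pm\|\theta_t\mp\theta^*\|\le C\Lambda/D\le\sqrt{d/n}\,\log d .$$

This proves part 1 and completes the proof of Theorem 2.4. Corollary 2.5 follows from Example 2.3 with $v=0$. ∎

## References

[1] L. Arnaboldi, Y. Dandi, F. Krzakala, L. Pesce, L. Stephan. Repetita iuvant: Data repetition allows SGD to learn high-dimensional multi-index functions. arXiv:2405.15459, 2024.

[2] A. Auffinger, G. Ben Arous, J. Černý. Random matrices and complexity of spin glasses. *Comm. Pure Appl. Math.*, 2013.

[3] G. Ben Arous, R. Gheissari, A. Jagannath. Algorithmic thresholds for tensor PCA. *Ann. Probab.*, 2020.

[4] G. Ben Arous, R. Gheissari, A. Jagannath. Online stochastic gradient descent on non-convex losses from high-dimensional inference. *J. Mach. Learn. Res.*, 2021.

[5] A. Bietti, J. Bruna, C. Sanford, M. J. Song. Learning single-index models with shallow neural networks. *NeurIPS*, 2022.

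[6] M. Celentano, C. Cheng, A. Montanari. The high-dimensional asymptotics of first order methods with random data. arXiv:2112.07572, 2021.

[7] S. Chen, R. Meka. Learning polynomials in few relevant dimensions. *COLT*, 2020.

[8] Yuchen Chen, Y. Shen. Learning single index model with gradient descent: spectral initialization and precise asymptotics. arXiv preprint, September 2025.

[9] Yuchen Chen, Y. Shen, X. Xu. Approximate message passing with random initialization for phase retrieval. arXiv:2608.01654, 2026.

[10] Yuxin Chen, Y. Chi, J. Fan, C. Ma. Gradient descent with random initialization: fast global convergence for nonconvex phase retrieval. *Math. Program.*, 2019.

[11] L. F. Cugliandolo, J. Kurchan. Analytical solution of the off-equilibrium dynamics of a long-range spin-glass model. *Phys. Rev. Lett.*, 1993.

[12] A. Damian, E. Nichani, R. Ge, J. D. Lee. Smoothing the landscape boosts the signal for SGD: Optimal sample complexity for learning single index models. *NeurIPS*, 2023.

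[13] A. Damian, L. Pillaud-Vivien, J. D. Lee, J. Bruna. Computational-statistical gaps in Gaussian single-index models. *COLT*, 2024.

[14] Y. Dandi, E. Troiani, L. Arnaboldi, L. Pesce, L. Zdeborová, F. Krzakala. The benefits of reusing batches for gradient descent in two-layer networks: Breaking the curse of information and leap exponents. arXiv:2402.03220, 2024.

[15] A. Douady, J. Oesterlé. Dimension de Hausdorff des attracteurs. *C. R. Acad. Sci. Paris*, 1980.

[16] Y. Gordon. Some inequalities for Gaussian processes and applications. *Israel J. Math.*, 1985.

[17] A. Guionnet, C. Mazza. Long time behaviour of the solution to non-linear Kraichnan equations. *Probab. Theory Related Fields*, 2005.

[18] F. Kovačević, H. C. Ji, D. Wu, M. Soltanolkotabi, M. Mondelli. Full-batch gradient descent outperforms one-pass SGD: Sample complexity separation in single-index learning. arXiv:2602.02431, 2026.

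[19] J. D. Lee, K. Oko, T. Suzuki, D. Wu. Neural network learns low-dimensional polynomials with SGD near the information-theoretic limit. arXiv:2406.01581, 2024.

[20] G. Li, W. Fan, Y. Wei. Approximate message passing from random initialization with applications to $\mathbb Z_2$ synchronization. *Proc. Natl. Acad. Sci.*, 2023.

[21] A. Montanari, Z. Wang. Phase transitions for feature learning in neural networks. arXiv:2602.01434, 2026.

[22] A. Mousavi-Hosseini, D. Wu, T. Suzuki, M. A. Erdogdu. Gradient-based feature learning under structured data. *NeurIPS*, 2023.

[23] S. Sarao Mannelli, G. Biroli, C. Cammarota, F. Krzakala, P. Urbani, L. Zdeborová. Complex dynamics in simple neural networks: Understanding gradient flow in phase retrieval. *NeurIPS*, 2020.

[24] M. Sellke. The threshold energy of low temperature Langevin dynamics for pure spherical spin glasses. *Comm. Pure Appl. Math.*, 2024.

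[25] C. Thrampoulidis, S. Oymak, B. Hassibi. Regularized linear regression: A precise analysis of the estimation error. *COLT*, 2015.

[26] K. C. Tsiolis, A. Mousavi-Hosseini, M. A. Erdogdu. From information to generative exponent: Learning rate induces phase transitions in SGD. arXiv:2510.21020, 2025.

[27] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.

[28] S. Wei, A. Damian, J. D. Lee. Improved high-dimensional estimation with Langevin dynamics and stochastic weight averaging. arXiv:2603.06028, 2026.
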